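\documentclass[twocolumn,showpacs,amsmath,amssymb,prl]{revtex4}

\begin{document}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}

\title{Non-Commutativity and Dimension Set the Size of Bell Violations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend the commutator bounds on the CHSH and Mermin parameters to all
correlation Bell inequalities, and show that the extension is sharp for
general two-outcome measurements. Each particle beyond the second multiplies
the largest violation by a factor of order $1+\kappa^{1/3}\sqrt d$, where $d$
is the rank of its state and $\kappa$ bounds the double commutators of its
observables. In particular, the largest violation by three $d$-level particles
has order exactly $\sqrt d$. This removes the logarithmic loss in the work of
Bri\"et, Vidick and Pisier, and solves a problem posed by Pisier. We further
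show that the violation by many $d$-level particles grows by a factor
$(1+o(1))\sqrt{\pi d/2}$ per particle. For qubits the factor is at least
$\sqrt{5/2}$, above the $\pi/2$ known from GHZ states.
\end{abstract}

\pacs{03.65.Ud, 03.67.Mn}
\maketitle

\section{Introduction}

Bell's theorem~\cite{Bell} tells us that quantum correlations can exceed the
limits obeyed by local hidden variables, but not by how much.
Clover~\cite{Clover} attributed the excess to the commutators of each
observer's measurements, and recovered the limits $2\sqrt2$ and $4$ by squaring
the CHSH and three-particle Mermin operators~\cite{CHSH,Mermin}. We do not rely
on his conclusions about locality. We take up the quantitative question that
his calculation raises: how large a violation can given commutators support,
if any inequality and any number of settings are allowed? The upper bound is
equation~\ref{eq:upper}. Equations~\ref{eq:dim} and~\ref{eq:sharp} show that it
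has the right order, and equations~\ref{eq:qubit} and~\ref{eq:rate} give the
growth with the number of particles.

\section{A General Commutator Bound}

For two settings per observer, the commutator identities go back to
Landau~\cite{Landau} and were carried to $n$ particles by Werner and
Wolf~\cite{WW}. For more settings, Tsirelson~\cite{Tsirelson} showed that two
particles violate a correlation inequality by at most the real Grothendieck
constant, $K_G<1.783$. Each further $d$-level particle adds at most a factor
$O(\sqrt d)$~\cite{PG,BV}, but that estimate does not see the commutators.
Nearly commuting observables can be measured one after
another~\cite{KKMTV,Hastings}, but the error then grows with the number of
settings. Our bound will not depend on that number.

Let observer $t=1,\dots,n$ have finitely many Hermitian operators $A_t(x)$,
with $\|A_t(x)\|\le1$, on a finite-dimensional space. These describe general
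two-outcome measurements; the projective ones have $A^2=1$. Real coefficients
$J$ define a Bell parameter and its local bound,
\begin{eqnarray}
S&=&\sum_x J(x_1,\dots,x_n)\,\tr\Big[\rho\bigotimes_tA_t(x_t)\Big]\ ,
\nonumber\\
L&=&\max_{|a_t(x)|\le1}\Big|\sum_xJ(x_1,\dots,x_n)\prod_ta_t(x_t)\Big|\ ,
\nonumber
\end{eqnarray}
where the $a_t(x)$ are real. The violation is $|S|/L$. Let $d_t$ be the rank of
the reduced state of particle $t$, and put
\begin{eqnarray}
\kappa_t=\max_{x,y}\big\|[A_t(x),[A_t(x),A_t(y)]]\big\|\le4\ .\nonumber
\end{eqnarray}
If $A^2=1$ then $[A,[A,B]]=2A[A,B]$, so for projective measurements $\kappa_t$
is twice the largest ordinary commutator norm. We write $\|\cdot\|_2$ for the
Hilbert-Schmidt norm. Gaussian variables are complex, with $\E|g|^2=1$.

\subsection{One Observer}

Single out one observer, with observables $A_x$ whose double commutators are
bounded by $\kappa>0$. Consider $W=\sum_xA_x\otimes T_x$, where the Hermitian
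operators $T_x$ act on the rest of the system and satisfy
\begin{eqnarray}
\Big\|\sum_xa_xT_x\Big\|\le1\quad\mbox{for all }a_x\in[-1,1]\ .
\label{eq:T}
\end{eqnarray}
For a vector with Schmidt decomposition $\xi=\sum_js_j|j\rangle|j\rangle$,
$s_j>0$, and a Hermitian $R$ on the observer's space, define
\begin{eqnarray}
N(\xi)=\sum_js_j\ ,\qquad
Q(R)=\sum_{jk}\frac{s_js_k}{s_j+s_k}\,|R_{jk}|^2\ .\nonumber
\end{eqnarray}
Since $s_js_k/(s_j+s_k)\le(s_j+s_k)/4$, we have
\begin{eqnarray}
Q(R)\le N\|R\|^2/2\ .\label{eq:Qnorm}
\end{eqnarray}

We first show that, for unit $\xi$ and any Hermitian $R_x$,
\begin{eqnarray}
\Big|\sum_x\langle\xi|R_x\otimes T_x|\xi\rangle\Big|
\le\sqrt{8N\max_xQ(R_x)}\ .\label{eq:weighted}
\end{eqnarray}
This is a weighted form of the dimension bound of Refs.~\cite{PG,BV}. Put
$b_x^2=\sum_{jk}s_j^2s_k|(T_x)_{jk}|^2$. The $x$ term equals
$\sum_{jk}s_js_k(R_x)_{jk}(T_x)_{jk}$, whose modulus is at most
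$\sqrt{2Q(R_x)}\,b_x$ by Cauchy-Schwarz. It remains to prove
$\sum_xb_x\le2\sqrt N$.

Take $u=\sum_js_jg_j|j\rangle$ and $v=\sum_k\sqrt{s_k}\,g'_k|k\rangle$, with
independent Gaussians. Any matrix $M$ has
$\E\|Mg'\|\ge\frac{\sqrt\pi}{2}\|M\|_2$, by its singular value decomposition,
concavity of the square root, and $\E|g|=\sqrt\pi/2$. Averaging over $u$ and
then $v$ therefore gives
$\E|\langle u|T_x|v\rangle|\ge\frac\pi4b_x$. On the other hand, $|z|$ is
$\pi/2$ times the average of $|{\rm Re}\,e^{i\theta}z|$ over $\theta$, so
equation~\ref{eq:T} gives
$\sum_x|\langle u|T_x|v\rangle|\le\frac\pi2\|u\|\|v\|$. As
$\E\|u\|\|v\|\le\sqrt N$, equation~\ref{eq:weighted} follows.

To bring in the commutators we charge a price for entanglement and perturb the
best state by a weak measurement. Weakening correlations by conditioning on
measurements is familiar from de Finetti arguments~\cite{BH}; here one
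infinitesimal step is enough. Put $\lambda=2\kappa^{1/3}$, and let $\xi$
maximize
\begin{eqnarray}
F(\xi)=\langle\xi|W|\xi\rangle-\lambda\|\xi\|\,N(\xi)\nonumber
\end{eqnarray}
over all unit vectors. Fix $A=A_x$, and set $a_x=\langle\xi|A|\xi\rangle$ and
$M_\pm=(\cos\tau A\pm\sin\tau A)/\sqrt2$. Because $F$ is homogeneous of degree
two and $M_+^2+M_-^2=1$,
\begin{eqnarray}
F(M_+\xi)+F(M_-\xi)\le F(\xi)\ .\label{eq:opt}
\end{eqnarray}
We expand this in $\tau$. For the first term of $F$,
\begin{eqnarray}
\sum_\pm M_\pm WM_\pm=W-\frac{\tau^2}{2}[A,[A,W]]+O(\tau^4)\ .\nonumber
\end{eqnarray}

For the second, write
$\|\xi\|N(\xi)=h(\omega)=(\tr\omega)^{1/2}\tr\omega^{1/2}$, where
$\omega={\rm diag}(s_j^2)$ is the reduced state of the rest of the system. The
function $h$ is smooth near $\omega$ on the support of $\omega$. The vectors
$M_\pm\xi$ have reduced operators $(\omega\pm\Delta)/2$ on that same support,
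with $\Delta_{jk}=s_js_k(\sin2\tau A)_{kj}$. Since $h$ is homogeneous of degree
one, their values of $h$ add up to
$h(\omega)+\frac12h''(\Delta,\Delta)+O(\tau^3)$.

Homogeneity also gives $h''(\omega,\cdot)=0$. We may thus replace $\Delta$ by
the traceless $\Delta^0=\Delta-(\tr\Delta)\omega$, whose entries are
$2\tau s_js_k(A-a_x)_{kj}+O(\tau^3)$. The divided-difference formula for the
second derivative of $\tr\omega^{1/2}$ yields
\begin{eqnarray}
h''(\Delta^0,\Delta^0)
&=&-\sum_{jk}\frac{|\Delta^0_{jk}|^2}{2s_js_k(s_j+s_k)}\nonumber\\
&=&-2\tau^2Q(A-a_x)+O(\tau^3)\ .\nonumber
\end{eqnarray}
The $\tau^2$ term of equation~\ref{eq:opt} now reads
\begin{eqnarray}
\lambda Q(A_x-a_x)\le\frac12\langle\xi|[A_x,[A_x,W]]|\xi\rangle\le\kappa N\ ,
\label{eq:variance}
\end{eqnarray}
where the last step applies equations~\ref{eq:Qnorm} and~\ref{eq:weighted} to
$R_y=[A_x,[A_x,A_y]]$.

Split each $A_x$ into $a_x$ and $A_x-a_x$. By equations~\ref{eq:T},
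\ref{eq:weighted} and~\ref{eq:variance},
\begin{eqnarray}
\langle\xi|W|\xi\rangle\le1+N\sqrt{8\kappa/\lambda}=1+\lambda N\ .\nonumber
\end{eqnarray}
The maximum of $F$ is therefore at most $1$, and {\em every} unit vector $\psi$
obeys
\begin{eqnarray}
\langle\psi|W|\psi\rangle\le1+2\kappa^{1/3}N(\psi)\ .\label{eq:one}
\end{eqnarray}
The case $\kappa=0$ follows as a limit.

\subsection{Many Observers}

In the Bell operator, replace the observables of particles $k+1,\dots,n$ by
numbers in $[-1,1]$, and compress the other particles to the supports of their
reduced states. Let $\beta_k$ be the largest norm so obtained. Then
$|S|\le\beta_n$ and $\beta_1\le L$, while $\beta_2\le K_GL$ is Tsirelson's
theorem. A unit vector in these supports has $N\le\sqrt{d_k}$ across the cut
between particle $k$ and the rest. Equation~\ref{eq:one}, rescaled and applied
with both signs of the $T_x$, gives
$\beta_k\le(1+2\kappa_k^{1/3}\sqrt{d_k})\,\beta_{k-1}$. Hence, for every
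inequality and every state,
\begin{eqnarray}
\frac{|S|}{L}\le K_G\,\Omega\ ,\qquad
\Omega=\prod_{t=3}^n\Big(1+2\kappa_t^{1/3}\sqrt{d_t}\Big)\ .
\label{eq:upper}
\end{eqnarray}
The constant $K_G$ may be replaced by $1+2\kappa_2^{1/3}\sqrt{d_2}$. In that
form the bound tends to Bell's $|S|\le L$ as the commutators vanish.

\section{Entanglement and Large Violations}

Let $V_n(d)$ be the supremum of $|S|/L$ for $n$ particles of dimension $d$.
With GHZ states of qubits, Mermin's violation grows by $\sqrt2$ per particle.
\.Zukowski raised this to $\pi/2$ by using many settings~\cite{Zukowski}. We
know of no larger rate for qubits; see Ref.~\cite{DVP} for recent work.

P\'erez-Garc\'{\i}a {\it et al.}~\cite{PG} discovered that $V_3(d)$ is
unbounded. Bri\"et and Vidick~\cite{BV} proved
$V_3(d)\ge c\sqrt d\,(\log d)^{-5/2}$, and Pisier~\cite{Pisier} refined their
argument to $V_n(d)\ge c_nd^{(n-2)/2}(\log d)^{-n/2}$. He reached $\sqrt d$
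without a logarithm when two of the three particles have dimension of order
$d^2$, and listed its removal at equal dimensions as an open problem. We keep
the Bri\"et-Vidick construction, in Pisier's two-vector form. The new
ingredient is the estimate of its local bound.

\subsection{From Wavefunctions to Inequalities}

Let $n\ge2$ particles have dimensions $d_t\ge2$, and put $d=\max_td_t$ and
$D=\prod_td_t$. Give observer $t$ a finitely supported probability distribution
$w_t$ on projective observables, and define its gain $G_t$ by
\begin{eqnarray}
\frac1{G_t}=\max_{|a|\le1}\big\|\E\,a(A)A\big\|_2
=\max_{\|Y\|_2=1}\E|\tr AY|\ ,\label{eq:gain}
\end{eqnarray}
with $A\sim w_t$, $a$ real and $Y$ Hermitian. For unit vectors
$\phi,\psi\in\C^D$ and independent $A_t\sim w_t$, put
\begin{eqnarray}
q&=&\E\,|\langle\phi|A_1\otimes\dots\otimes A_n|\psi\rangle|^2\ ,\nonumber\\
\mu&=&\max_{\|X_t\|_2\le1}
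|\langle\phi|X_1\otimes\dots\otimes X_n|\psi\rangle|\ .\nonumber
\end{eqnarray}
Consider the complex coefficients
$\langle\psi|\bigotimes_tA_t|\phi\rangle\prod_tw_t(A_t)$. Their local bound is
at most $\mu/\prod_tG_t$, and their Bell operator $B$ has
$\langle\phi|B|\psi\rangle=q$. Either their real or their imaginary parts
define a Hermitian Bell operator of norm at least $q/2$, with no larger local
bound. An extremal eigenvector of that operator achieves
\begin{eqnarray}
\frac{|S|}{L}\ge\frac{q}{2\mu}\prod_tG_t\ .\label{eq:recipe}
\end{eqnarray}

\subsection{The Random Wavefunction}

We need an estimate for polynomial families of vectors, which we obtain from a
moment argument in the spirit of Barvinok~\cite{Barvinok}. Let
$P:\C^p\to\C^D$ be a nonzero polynomial map of degree at most $\delta$, with
$p,\delta\ge2$, and let $g$ be a Gaussian vector. We claim that
\begin{eqnarray}
Z=\sup_{P(z)\ne0}\frac{|\langle g|P(z)\rangle|}{\|P(z)\|}
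\quad\mbox{obeys}\quad\E Z^{2p}\le(7\delta p)^p\ .\label{eq:poly}
\end{eqnarray}
As $g$ varies, the bounded functions
$f_g(z)=\langle g|P(z)\rangle^{2p}/\|P(z)\|^{2p}$ span a space of dimension
\begin{eqnarray}
r\le\binom{p+2p\delta}{p}\le[e(1+2\delta)]^p\le(7\delta)^p\ .\nonumber
\end{eqnarray}
Take a basis $f_1,\dots,f_r$, and points $z_1,\dots,z_r$ at which
$|\det f_i(z_j)|$ is at least half its supremum. By Cramer's rule, every $f$ in
the space has $\sup|f|\le2\sum_j|f(z_j)|$. Since $\E|f_g(z_j)|=p!$ and
$2\,p!\le p^p$, the claim follows.

Let $\alpha(\psi)$ be the largest overlap of $\psi$ with a unit product vector.
Product vectors form a polynomial family with $p=nd$ and $\delta=n$, so
$\E\,\alpha(g)^2\le7n^2d$. As $\E\|g\|^2=D$, some unit vector has
\begin{eqnarray}
\alpha(\psi)\le n\sqrt{7d/D}\ .\label{eq:alpha}
\end{eqnarray}

Now fix any $\psi$, and consider $\chi=(X_1\otimes\dots\otimes X_n)\psi$ with
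$\|X_t\|_2\le1$. The earlier proofs split each $X_t$ according to its singular
values, which costs $\sqrt{\log d}$ per particle. We split $\chi$ itself,
because its Schmidt coefficients are {\em summable}.

To see this, let $\zeta=(\bigotimes_{t'\ne t}X_{t'})\psi$. Each
$X_{t'}^\dagger X_{t'}$ is a mixture of pure states of total weight at most
one, so $\|\zeta\|\le\alpha(\psi)$. Regard $\chi=X_t\zeta$ as a matrix across
the cut between particle $t$ and the rest, with singular values
$s_{t,1}\ge s_{t,2}\ge\cdots$. The Cauchy-Schwarz inequality for the trace norm
gives
\begin{eqnarray}
\sum_is_{t,i}\le\|X_t\|_2\,\|\zeta\|\le\alpha(\psi)\ .\label{eq:nuclear}
\end{eqnarray}

Let $\Pi_{t,j}$ project particle $t$ on its first $2^j-1$ Schmidt vectors, and
put $\chi_j=(\bigotimes_t\Pi_{t,j})\chi$. This is the truncation used in the
higher-order singular value decomposition~\cite{HOSVD}. We have $\chi_0=0$, and
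$\chi_j=\chi$ once $2^j>d$. The projections are nested, so
\begin{eqnarray}
\|\chi_{j+1}-\chi_j\|&\le&\|\chi-\chi_j\|
\le\sum_t\|(1-\Pi_{t,j})\chi\|\nonumber\\
&\le&\sum_t\sum_{l\ge j}2^{l/2}s_{t,2^l}\ .\nonumber
\end{eqnarray}
Using $\sum_{j\le l}2^{j/2}\le(2+\sqrt2)2^{l/2}$,
$\sum_l2^ls_{t,2^l}\le2\sum_is_{t,i}$ and equation~\ref{eq:nuclear}, we find
\begin{eqnarray}
\sum_{j\ge0}2^{j/2}\|\chi_{j+1}-\chi_j\|\le7n\,\alpha(\psi)\ .
\label{eq:chain}
\end{eqnarray}

The matrix $\Pi_{t,j}X_t$ has rank below $2^j$, so it is the product of a
$d_t\times2^j$ and a $2^j\times d_t$ matrix. Whatever the $X_t$ are, the
difference $\chi_{j+1}-\chi_j$ therefore lies in the image of one polynomial
map, which depends only on $\psi$ and $j$. That map has degree $2n$, and
$p_j=6nd\,2^j$ variables suffice. Let $Z_j$ be its supremum in
equation~\ref{eq:poly}. For $u\ge2$, Markov's inequality gives
\begin{eqnarray}
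\Pr\big[\exists j:Z_j^2>84\,u\,n^2d\,2^j\big]\le\sum_ju^{-p_j}\le2u^{-24}\ .
\nonumber
\end{eqnarray}
Outside this event we combine
$|\langle g|\chi\rangle|\le\sum_jZ_j\|\chi_{j+1}-\chi_j\|$ with
equation~\ref{eq:chain} to obtain
\begin{eqnarray}
\max_{\|X_t\|_2\le1}\Big|\langle g|\bigotimes_tX_t|\psi\rangle\Big|
\le91\sqrt{\frac{ud}{2}}\;n^2\alpha(\psi)\ .\label{eq:key}
\end{eqnarray}

Integrating over $u$, and taking for $\psi$ an independent Gaussian vector
$g'$, we get
\begin{eqnarray}
\E\max_{\|X_t\|_2\le1}\Big|\langle g|\bigotimes_tX_t|g'\rangle\Big|\le Cn^3d
\nonumber
\end{eqnarray}
with an absolute constant $C$. The same holds for real Gaussians, by averaging
out the imaginary parts. For $n=3$ this is Theorem~1.1 of Ref.~\cite{Pisier}
without its factor $(\log d)^{3/2}$, which is what Pisier asked for.

To build the inequality, take $\psi$ from equation~\ref{eq:alpha} and
$\phi=g/\|g\|$. The overlap of $\phi$ with a fixed unit vector has second
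moment $1/D$ and fourth moment at most $2/D^2$. Thus $q$ has mean $1/D$ and
second moment at most $2/D^2$, and by the Paley-Zygmund inequality $q\ge1/(2D)$
with probability at least $1/8$. Independently of $\phi$, Cantelli's inequality
gives $\|g\|^2\ge D/2$ with probability at least $1/2$.

Since $1/16>2^{-23}$, some $g$ has both properties and also satisfies
equation~\ref{eq:key} with $u=2$. For this $g$,
\begin{eqnarray}
\mu\le91\sqrt{14}\,n^3d/D\le350\,n^3d/D\ .\nonumber
\end{eqnarray}
By equation~\ref{eq:recipe}, for any choice of the $w_t$ there are a state and
an inequality with
\begin{eqnarray}
\frac{|S|}{L}\ge\frac{1}{1400\,n^3d}\prod_{t=1}^nG_t\ .\label{eq:lower}
\end{eqnarray}

\subsection{Choosing the Settings}

\subsubsection{Sharpness and Dimension}

If $\E(\tr AY)^2=\|Y\|_2^2/d$ for all Hermitian $Y$, equation~\ref{eq:gain}
gives $G\ge\sqrt d$. When $d$ is a power of two, the uniform distribution on
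the $d^2$ Pauli operators has this property.

For general $d$, take a unitarily invariant distribution with
$\E(\tr A)^2=1$. For odd $d$ we use $\tr A=1$. For even $d$ we use $\tr A=2$
with probability $1/4$, and $\tr A=0$ otherwise. The quadratic form
$\E(\tr AY)^2$ then has eigenvalue $1/d$ along the identity, is scalar on the
traceless matrices, and has trace $d$. All its eigenvalues are thus $1/d$.
Carath\'eodory's theorem supplies a finitely supported distribution with the
same second moments.

Equations~\ref{eq:lower} and~\ref{eq:upper} now give, for all $n,d\ge2$,
\begin{eqnarray}
\frac{d^{(n-2)/2}}{1400\,n^3}\le V_n(d)\le K_G\big(5\sqrt d\big)^{n-2}\ .
\label{eq:dim}
\end{eqnarray}
For each $n$, the largest violation has order exactly $d^{(n-2)/2}$, and
projective measurements attain it. With Pauli settings we also get a violation
of order $m^{(n-2)/4}$ from $m$ settings per observer, again with no logarithm.

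\subsubsection{Sharpness and Commutators}

Prescribe upper limits $d_t\ge1$ and $\kappa_t\in[0,4]$ for $t\ge3$, leave the
first two particles unrestricted, and let $V$ be the supremum of $|S|/L$. Put
$\eta_t=(\kappa_t/4)^{1/3}$.

An observer with $\eta_t\sqrt{d_t}\le1$ is given the identity as the only
setting. To the others, together with two particles of dimension
$d=\max(2,d_3,\dots,d_n)$, we apply equation~\ref{eq:lower} with the settings
just described. We then replace each of their $A_t$, $t\ge3$, by $\eta_tA_t$,
which brings the double commutators down to at most $\kappa_t$. The remaining
violation is at least $\prod_{t\ge3}\max(1,\eta_t\sqrt{d_t})/(1400n^3)$. Since
$1+2\kappa^{1/3}\sqrt d\le5\max(1,\eta\sqrt d)$,
\begin{eqnarray}
\frac{\Omega}{1400\,n^3\,5^{n-2}}\le V\le K_G\,\Omega\ .\label{eq:sharp}
\end{eqnarray}
Equation~\ref{eq:upper} is therefore optimal in all the $\kappa_t$ and $d_t$ at
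once, up to a factor depending only on $n$.

The observables $\eta A$ are not projective. To stay projective, give each
setting $x$ an auxiliary qubit in the $+1$ eigenstate of $\sigma_1$, and
measure
\begin{eqnarray}
A'_x=\cos\theta\;1\otimes\sigma_3^{(x)}
+\sin\theta\;A_x\otimes\sigma_1^{(x)}\ .\nonumber
\end{eqnarray}
These operators square to $1$, have $\kappa\le4\sin^2\theta$, and give the
statistics of $A_x\sin\theta$. The rank of the state is unchanged. For
projective measurements, the lower bound in equation~\ref{eq:sharp} thus holds
with $\kappa_t^{1/2}$ in place of $\kappa_t^{1/3}$.

\subsubsection{Growth with the Number of Particles}

Multiplying inequalities for separate groups of particles gives
$V_{n+n'}\ge V_nV_{n'}$, so the rate $R(d)=\lim_nV_n(d)^{1/n}$ exists. The loss
in equation~\ref{eq:lower} is only polynomial in $n$, and so $R(d)\ge G$ for
every distribution of settings. Continuous distributions are allowed here,
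since rounding $A$ to a fine finite net changes equation~\ref{eq:gain}
arbitrarily little.

For qubits, take $A=1$ with probability $1/5$, and otherwise a spin component
along a uniformly random axis. For
$Y=(y_0+\vec y\cdot\vec\sigma)/\sqrt2$ with $y_0^2+|\vec y|^2=1$, we have
$\E|\tr AY|=\sqrt2\,(|y_0|+2|\vec y|)/5\le\sqrt{2/5}$. Hence
\begin{eqnarray}
R(2)\ge\sqrt{5/2}>\pi/2\ .\label{eq:qubit}
\end{eqnarray}

For large even $d$, let $A$ be a Haar-random conjugate of a traceless
projective observable. It suffices to consider traceless $Y$ with $\|Y\|_2=1$.
Then $f=\tr AY$ has variance $\sigma^2=d/(d^2-1)$. We show that $f$ is nearly
normal by Meckes' eigenfunction method~\cite{Meckes}.

Let $H_b$ be an orthonormal basis of the Hermitian matrices, and let
$\partial_b$ differentiate along $e^{i\tau H_b}Ae^{-i\tau H_b}$. Then
\begin{eqnarray}
\sum_b\partial_b^2f=-2d\,f\ ,\quad
\Gamma\equiv\sum_b(\partial_bf)^2=2-2\tr(AYAY)\ .\nonumber
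\end{eqnarray}
Integration by parts gives $\E\,\Gamma=2d\sigma^2\ge2$ and, for $z=f/\sigma$
and continuously differentiable $u$,
$\E[zu(z)]=\E[u'(z)\Gamma]/\E\,\Gamma$. Moreover
$\sum_b(\partial_b\Gamma)^2=16\|[A,YAY]\|_2^2\le64$. The Poincar\'e inequality
on $U(d)$, ${\rm Var}\,\Gamma\le(C/d)\,\E\sum_b(\partial_b\Gamma)^2$~\cite{MM},
makes the variance of $\Gamma$ of order at most $1/d$.

Stein's equation $u'(z)-zu(z)=|z|-\sqrt{2/\pi}$ has a solution with
$|u'|\le1$~\cite{CGS}. Uniformly in $Y$, therefore,
\begin{eqnarray}
\Big|\E|z|-\sqrt{2/\pi}\Big|\le\E\Big|1-\frac{\Gamma}{\E\,\Gamma}\Big|
=O(d^{-1/2})\ .\nonumber
\end{eqnarray}
This gives $G=(1+o(1))\sqrt{\pi d/2}$. For odd $d$ we use $R(d)\ge R(d-1)$.

For the converse we use the covariant measurement
$d\,|v\rangle\langle v|$, with $v$ uniform on the unit sphere, as in local
models of Werner's type~\cite{Werner}. Let $A=2P-1$, where $P$ is a projection
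of rank $0<r<d$. The variable $y=\langle v|P|v\rangle$ has the
${\rm Beta}(r,d-r)$ law; let $y_*$ be its median. The operator
$d\,\E[\sgn(y-y_*)|v\rangle\langle v|]$ is traceless and commutes with
$U(r)\times U(d-r)$, so it is a multiple of $P-r/d$. Its trace against $P$
fixes the multiple, and we find
\begin{eqnarray}
A&=&d\,\E\big[a(v)\,|v\rangle\langle v|\big]\ ,\nonumber\\
a(v)&=&\frac{2r}{d}-1+\frac{2r(d-r)}{d^2\,\E|y-y_*|}\,\sgn(y-y_*)\ .\nonumber
\end{eqnarray}
Let $K_d\ge1$ be the largest value of $|a|$ over $r$ and $v$. By convexity,
every observable has such a representation with $|a|\le K_d$. The outcomes
$v_1,\dots,v_n$ then serve as hidden variables for the responses $a/K_d$, so
$V_n(d)\le K_d^n$.

Let $d\to\infty$. Along a sequence on which $r$ and $d-r$ both diverge, $y$ is
asymptotically normal with variance $r(d-r)/[d^2(d+1)]$, and
$|a|\le(1+o(1))\sqrt{\pi d/2}$. If instead $r$ or $d-r$ is fixed, then
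$d\cdot y$ or $d\cdot(1-y)$ tends to a Gamma law, and $|a|$ stays bounded.
Every sequence has a subsequence of one of these kinds. The two bounds on the
rate therefore meet:
\begin{eqnarray}
\lim_{d\to\infty}\frac{R(d)}{\sqrt d}=\sqrt{\frac\pi2}\ .\label{eq:rate}
\end{eqnarray}

\subsection{A Wavefunction without Randomness}

The inequalities above are random, as are those of Refs.~\cite{PG,BV,Pisier},
and Pisier also asked for explicit ones. Equation~\ref{eq:recipe} gives an
explicit family with a smaller, but still unbounded, violation.

Let $k\ge2$ be a power of two and $\ell=2^{k^2/2}$. Take $k^2$ anticommuting
projective observables $\gamma_a$ on $\C^\ell=\C^k\otimes\C^{\ell/k}$, and the
$k^2$ Pauli operators $P_a$ on $\C^k$. Writing
$|M\rangle=\sum_{ij}M_{ij}|i\rangle|j\rangle$, put
\begin{eqnarray}
\phi=\frac{1}{k\sqrt\ell}\sum_a|a\rangle|\gamma_a\rangle\ ,\quad
\psi=\frac{1}{k\sqrt\ell}\sum_a|a\rangle|P_a\otimes1\rangle\ .\nonumber
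\end{eqnarray}
Given $X,Y,Z$ of unit Hilbert-Schmidt norm, let $W_a=\sum_bX_{ab}P_b$, so that
$\sum_a\|W_a\|_2^2=k$. Cut $Y$ and $\bar Z$ into $\ell\times k$ blocks $Y_i$
and $Z_i$, one for each basis vector of $\C^{\ell/k}$. Then
\begin{eqnarray}
k^2\ell\,\langle\phi|X\otimes Y\otimes Z|\psi\rangle
=\sum_{i,a}\tr\big(W_aZ_i^\dagger\gamma_aY_i\big)\ .\nonumber
\end{eqnarray}
Anticommutation gives $\|\sum_ac_a\gamma_a\|\le\sqrt2\,\|c\|$ for complex $c$,
or equivalently $\sum_a|\langle z|\gamma_a|y\rangle|^2\le2\|z\|^2\|y\|^2$.
Summing over columns,
$\sum_a\|Z_i^\dagger\gamma_aY_i\|_2^2\le2\|Z_i\|_2^2\|Y_i\|_2^2$.
Cauchy-Schwarz in $a$ and then in $i$ gives $\mu\le\sqrt{2k}/(k^2\ell)$.

With uniform Pauli settings for all three observers, $q=1/D$ and
$\prod_tG_t\ge\sqrt D$, where $D=k^2\ell^2$. Hence $|S|/L\ge\sqrt{k/8}$. In
terms of the number of settings, $m=\ell^2$, this is of order $(\log m)^{1/4}$.

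\section{Conclusion}

We have shown that local commutators and local rank together bound the
violation of every correlation Bell inequality, however many settings it uses.
For general two-outcome measurements and a fixed number of particles, the bound
is attained up to a constant. In particular, $n$ particles of dimension $d$
reach the order $d^{(n-2)/2}$, with no logarithmic loss.

We have also shown that the growth per particle is asymptotically
$\sqrt{\pi d/2}$. This is the factor by which an observer's responses must
shrink before a single measurement can supply them all, so in high dimension
the violation uses essentially all of the available incompatibility.

Three questions remain open here. For projective measurements we have placed
the exponent of $\kappa$ only between $1/3$ and $1/2$. The exact qubit rate
$R(2)$ is undetermined. And for three observers with $m$ settings each, we have
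not closed the gap between $m^{1/4}$ and the upper bound of order
$m^{1/2}$~\cite{BV}.

\end{document}
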